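\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\db}{\bar\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[SPECIAL MANIFOLDS AND THE KOBAYASHI PSEUDOMETRIC]{VANISHING OF THE KOBAYASHI PSEUDOMETRIC ON SPECIAL COMPACT K\"AHLER MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
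\maketitle

\section{\bf INTRODUCTION.}

We prove that the Kobayashi pseudometric of a special compact K\"ahler manifold vanishes identically, in every dimension, whether or not the manifold is projective. This is the second assertion of Campana's conjecture [C04a, 7.1]. The first, on the fundamental group, is the subject of [O26a]. We show more: any finite collection of jets, at any points of a disc, is interpolated by a holomorphic map from that disc (Theorem \ref{main}). The proof uses the K\"ahler minimal model program, which we quote from recent preprints as Theorem \ref{mmp}. Sections 3--7 do not depend on it.

The main step (\S\S 4--6) is a gluing theorem for sections of a K\"ahler fibration whose fibres have nonnegative first Chern class. Two sections over adjacent rectangles are joined through a branch point, which is then pushed along the common side. A variational problem shows that the area stays finite during this motion. No projective embedding is available, and the sections must avoid the singularities of the fibres. Both difficulties are met by barriers: Laurent coefficients exclude bubbles, and the pseudoconcavity of the smooth locus (\S 7) keeps the boundary away from the singularities.

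One consequence, independent of the minimal model program, is that the pseudometric vanishes on the {\it smooth locus} of each of the orbifolds with $c_1=0$ studied in [C04a] (Corollary \ref{cy}). This includes the normal $K3$ surfaces which are not good.

The conjecture was checked in [C04a, 7.2] for certain elliptic threefolds, using [BL00]. See [KLV14] and [KL22] for $K3$ surfaces and many symplectic varieties, and [CW23], [XZ26], [O26c] for stronger flexibility properties of rationally connected manifolds and $K3$ surfaces. The second variation of extremal discs along frames which are unitary on the boundary comes from [O26b], where hyperbolic K\"ahler manifolds are shown to be canonically polarised, and from [DGX26]; see also [I26] and [LSWZ26]. From [O26b] we also take the small area term which makes an extremal disc regular. The merging of rectangles is Cartan's, the motion of the branch point is a Schiffer variation, and the perturbations of \S 5 are in the spirit of [BP87]. Our method produces arbitrarily large discs, but not entire curves.

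\section{\bf R\'ESUM\'E.}

Sur une vari\'et\'e k\"ahl\'erienne compacte sp\'eciale, tout probl\`eme fini d'interpolation par un disque holomorphe a une solution. Sa pseudo-m\'etrique de Kobayashi est donc nulle, comme le pr\'evoyait Campana. Le programme des mod\`eles minimaux ram\`ene cet \'enonc\'e au recollement des sections locales d'une fibration \`a fibres klt, de Fano ou de Calabi-Yau. Ce recollement s'obtient par une m\'ethode variationnelle.

\section{\bf ORBIFOLD DISCS.}

\begin{definition} An {\bf orbifold} $Y=(Y_0,\Delta)$ is here a complex manifold $Y_0$ with a simple normal crossing divisor $\Delta=\sum(1-1/m_i)D_i$, the $m_i$ being positive integers. Its charts are obtained by extracting an $m_i$-th root of a local equation of each $D_i$. A holomorphic map $f$ from a Riemann surface to $Y_0$, with image not in ${\rm Supp}\,\Delta$, is a {\bf map to $Y$} if $m_i$ divides $f^*D_i$ for all $i$.
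\end{definition}

Tensors, metrics and submersions on $Y$ are understood in the charts. If $s_i$ defines $D_i$, then $Y$ is the quotient by a torus of the manifold
$$P=\{(y,(w_i),(u_i)):\ w_i\in{\mathcal O}(D_i)_y\setminus 0,\ u_i\in\C,\ s_i(y)=u_i^{m_i}w_i\}.$$
Discs in $Y$ lift to $P$, so the usual theorems on approximation and deformation of discs apply to $Y$. If $\omega_0$ is a K\"ahler form on $Y_0$, then adding the potential $c\sum\|s_i\|^{2/m_i}$, with $c>0$ small, gives a K\"ahler form on any relatively compact part of $Y$.

We identify real $(1,1)$-forms with Hermitian forms. We write $\cL u$ for the Levi form of a function $u$, and $\det h$ for the volume form of a metric $h$. A volume form has ${\rm Ric}\geq0$ if the logarithm of its density in charts is plurisuperharmonic. Integrals over plane domains use Lebesgue measure divided by $\pi$. If $F(x,\eps)$ is a holomorphic map to a K\"ahler orbifold, closedness of the K\"ahler form gives
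\begin{equation}\label{closed}
\partial_\eps|F_x|^2=\partial_x\langle F_\eps,F_x\rangle,\qquad
\partial_\eps\db_\eps|F_x|^2=\partial_x\db_x|F_\eps|^2 .
\end{equation}

We use the standard $\eps$-regularity estimate. If the target has bounded curvature, there is $\hbar>0$ such that $|f'(x)|^2\leq C\rho^{-2}\int_{D(x,\rho)}|f'|^2$ whenever this integral is less than $\hbar$. Thus a sequence of maps of bounded area into a compact set subconverges away from finitely many points. At these the limit of the area measures has {\bf atoms}, of mass at least $\hbar$. The limit extends across them as a map to $Y_0$.

Let $\Omega$ be a smooth Jordan domain, and let $f:\bar\Omega\to Y$ be of class $W^{1,3}$ and holomorphic in $\Omega$. We quote the following form of the Wiener--Masani factorisation ([WM57]; for this regularity, [O26b, \S 4] and [I26]).

\begin{lemma}\label{frame} For any Hermitian metric of class $W^{1,3}$ on $f^*T_Y$, there is a holomorphic frame of class $W^{1,3}$ on $\bar\Omega$ which is orthonormal on $\partial\Omega$.
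\end{lemma}

\begin{lemma}\label{deform} Let $\iota_\eps:\bar\Omega\to\C$ be smooth embeddings, holomorphic in $\eps$, and holomorphic in $x$ near $\partial\Omega$, with $\iota_0={\rm id}$. Put $\chi=\partial_\eps\iota_\eps|_0$. Let $v$ be a holomorphic section of $f^*T_Y$ on $\Omega$ with $v+\chi f'\in W^{1,3}$.

Then there are maps $F(\cdot,\eps):\iota_\eps(\bar\Omega)\to Y$, holomorphic in $(x,\eps)$, with $F=f$ and $F_\eps=v$ at $\eps=0$, such that $\eps\mapsto F(\iota_\eps(\cdot),\eps)$ is holomorphic with values in $W^{1,3}$.
\end{lemma}

{\bf Proof:} The coefficient $\mu_\eps=\db\iota_\eps/\partial\iota_\eps$ is holomorphic in $\eps$. So $\db\tilde F=\mu_\eps\partial\tilde F$ is a holomorphic equation for $(\tilde F,\eps)$, with $\tilde F$ in the complex Banach manifold of $W^{1,3}$ maps. Its linearisation in $\tilde F$ at $(f,0)$ is $\db:W^{1,3}\to L^3$, which has the Cauchy transform, in a holomorphic frame, as a right inverse. The solutions therefore form a manifold, to which $(v+\chi f',1)$ is tangent. Take a holomorphic curve with this tangent and compose with $\iota_\eps^{-1}$. $\square$

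\section{\bf THE GLUING THEOREM.}

Let $B\subset\C$ be open and let $S\subset B$ be finite. Let $(Y,\omega)$ be a K\"ahler orbifold of dimension $n+1\geq2$, with a proper holomorphic map $t:Y\to B$. Let $E$ be a divisor, and put $U=Y\setminus E$. Denote by $s_i$ the sections defining the components $E_i$ of $E$ which lie in no fibre.

\begin{theorem}\label{glue} Assume the following.

{\bf (1)} $t:U\to B$ is a surjective submersion. Above $B\setminus S$, the map $t:Y\to B$ is a submersion with connected fibres.

{\bf (2)} $U$ has a smooth positive volume form $dV$ with ${\rm Ric}\geq0$, and $dV/\det\omega$ is bounded above each compact subset of $B\setminus S$.

{\bf (3)} For each compact $\cK\subset B\setminus S$ there are a function $\Phi=e^\varphi\prod\|s_i\|^{-2p_i}\geq1$, with $\varphi$ smooth on $Y$ and integers $p_i\geq3$, a continuous metric $h_0$ on $U$ above $\cK$, a constant $C$ and an integer $q$, such that above $\cK$, for all $\lambda\geq1$,
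$$\omega+\cL\Phi\leq h_0\leq C\Phi^q\omega,\qquad
\det(h_0+\lambda|dt|^2)\leq C\lambda\,dV,\qquad \det\omega\leq C\Phi^qdV.$$

Then $U\to B$ has a holomorphic section near every closed rectangle in $B$.
\end{theorem}

Enlarge the rectangle slightly and subdivide it by a fine grid whose lines miss $S$. By (1), each cell has a section in its neighbourhood. So it suffices to show that if two closed rectangles $R_1,R_2$ with a common side have sections near them, then so does $R_1\cup R_2$. The rest of this section sets up the problem; \S\S 5 and 6 solve it.

\medskip
{\bf The moving branch point.} After an affine change of $t$, the common side lies in $(0,1)$, and $[0,1]\subset B\setminus S$. Put $b_\tau(x)=x^2+\tau$. Lift $R_1$ and $R_2$ by $b_0$ to the closed upper half-plane. The lifts are disjoint; let $Q$ be their union with $[-1,1]$.

The two sections define a lift of $b_0$ to $U$ near the two lifted rectangles. It extends smoothly along $[-1,1]$, the fibres being connected. Mergelyan's theorem for sections of submersions [F17, \S 3.8] gives a holomorphic map $f_0$ from a neighbourhood of $Q$ to $U$ with $t\circ f_0=b_0$.

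Choose an analytic Jordan domain $\Omega_0\supset Q$, relatively compact in this neighbourhood, with $b_0(\bar\Omega_0\setminus Q)\cap S=\emptyset$. Let $z$ map $\Omega_0$ conformally onto the unit disc, and choose $r_1<r_0<1$ with $Q\subset\{|z|<r_1\}$. For $\kappa>0$ small, let
$$O=\{\tau:\ -\kappa\leq{\rm Re}\,\tau\leq1,\ |{\rm Im}\,\tau|\leq\kappa\}.$$
The map $x\mapsto x\sqrt{1-\tau/x^2}$ is univalent outside $[-\sqrt\tau,\sqrt\tau]$ and carries $b_0$ to $b_\tau$. Use it to transport the {\bf collar} $r_1\leq|z|\leq1$, together with its coordinate $z$. For $\tau\in O$ and $r\in[r_1,1]$, let $\Omega_{\tau,r}\ni0$ be the domain bounded by the transported circle $|z|=r$. We write $\oint$ for the mean on that circle.

On the collar, $b_\tau$ is a function of $z$ independent of $\tau$. By the argument principle, $b_\tau(\Omega_{\tau,r})\subset b_0(\Omega_0)$. Moreover,
\begin{equation}\label{end}
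\text{if ${\rm Re}\,\tau=1$, the branch $i\sqrt{\tau-t}$ of $b_\tau^{-1}$ maps $R_1\cup R_2$ into $\Omega_{\tau,r_1}$.}
\end{equation}
Indeed, for $\tau=1$ its values lie in the image of $Q\setminus[-1,1]$ or on the slit $i[-1,1]$. The general case follows since $\kappa$ is small.

Fix small $\rho,\eta>0$. We require that the closed $\eta$-neighbourhood of $b_0(\bar\Omega_0)$ lie in $B$, and that the closed $\eta$-neighbourhood $\cK$ of the images of the collar and of $\{|x|\leq2\rho\}$ under all the $b_\tau$ miss $S$. Take $\Phi$ and $h_0$ for this $\cK$.

For $r\geq r_0$, define $G$ on $\Omega_{\tau,r}$ as a regularised minimum of $r^2-|z|^2$ and $c(C-|x|^{1/n})$, with $C$ large and then $c$ small. It equals the first function near the boundary and the second off the collar. It is positive inside and nondecreasing in $r$, and
\begin{equation}\label{nu}
\nu:=-\partial_x\db_xG\geq c'|x|^{1/n-2}.
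\end{equation}

{\bf The functional.} Let $\cM$ be the set of triples $(\tau,r,f)$ where $\tau\in O$, $r\in[r_0,1]$, and $f:\bar\Omega_{\tau,r}\to U$ is of class $W^{1,3}$, holomorphic inside, and satisfies $|\gamma|<\eta$ on $\bar\Omega_{\tau,r}$. Here
$$\gamma=t\circ f-b_\tau$$
measures the failure of $f$ to lift $b_\tau$. Put $\Theta(\gamma)=-\log(1-|\gamma|^2/\eta^2)$. Regard $\hat f=(f,\gamma)$ as a map to $Y\times D(0,\eta)$, the second factor having the hyperbolic metric $\cL\Theta$. Set
$$\cA=\int|\hat f'|^2,\qquad \cE=\int G|f'|^2+\oint\Phi(f)+\delta\cA\ \geq1,$$
$$J=\log\cE+K\oint\Theta(\gamma)+K(1-r)-\psi(\tau),$$
$$\psi(\tau)=\sqrt K\exp\big(A\,(3+{\rm Re}\,\tau-2({\rm Im}\,\tau)^2/\kappa^2)\big)\ \geq\sqrt K.$$
We choose first $A$ large, then $K$ large, and finally $\delta\in(0,1)$ small.

Comparison with $(0,1,f_0)$ shows that on $\cM_1=\{J\leq\inf J+1\}$ we have
\begin{equation}\label{budget}
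0\leq\log\cE+K\oint\Theta+K(1-r)\leq C_0+\psi(\tau)-\psi(0)\leq\psi(\tau)\leq e^{4A}\sqrt K,
\end{equation}
with $C_0$ independent of $A,K,\delta$. So, for $K$ large, $r>r_0$ and $\oint\Theta\leq e^{4A}/\sqrt K\leq1$. Also $\cE\leq M$, where $M$ is independent of $\delta$. Finally, $\tau$ lies on no side of $O$ other than ${\rm Re}\,\tau=1$, since $\psi\leq e^{-A\kappa}\psi(0)$ on the other three.

\begin{proposition}\label{reach} For a suitable $A$, all large $K$, and $\delta$ small in terms of $K$, the set $\cM_1$ contains a triple with $\tau\in\partial O$.
\end{proposition}

This implies Theorem \ref{glue}. Such a triple has ${\rm Re}\,\tau=1$, and $\gamma\to0$ uniformly on $\Omega_{\tau,r_1}$ as $K\to\infty$. By (\ref{end}) and Rouch\'e's theorem, $t\circ f$ then has an inverse branch near $R_1\cup R_2$. Its composite with $f$ is the required section.

\section{\bf EXTREMAL DISCS.}

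In this section $A,K,\delta$ are fixed. A limit of maps to $U$ may meet $E$ if it has atoms, so we perturb $J$ to exclude them.

Consider the test integrals
$$\int\phi(x,\tau,r)|f'|^2,\qquad \int\phi(x,\tau,r,f(x)),$$
where $\phi$ is smooth with compact support in $\{x\in\Omega_{\tau,r}\}$. Take a countable dense family $(I_j)$ of them. On $\cM_1$ define a distance by
$${\rm d}^2=|\tau-\tau'|^2+|r-r'|^2+\sum_j c_j|I_j(f)-I_j(f')|^2,$$
the primes here denoting a second triple. Use (\ref{closed}) and integrate by parts. If the $c_j>0$ decrease fast enough, independently of $\delta$, then for every $m$:

-- ${\rm d}^2(\cdot,m)$ is Lipschitz under restriction of $f$ to smaller $r$;

-- along a family as in Lemma \ref{deform}, with $\tau$ fixed or replaced by $\tau+\eps$, the derivatives $\partial_\eps$ and $\partial_\eps\db_\eps$ of ${\rm d}^2(\cdot,m)$ are bounded by $1+\int G|v|^2$.

Since $\cA\leq M/\delta$, the completion $\bar\cM_1$ is compact. Its points consist of $\tau$, $r$, a limit map $f$, and finitely many atoms. Boundary values subconverge in $L^2$, by compactness of the trace on $W^{1,2}$. For $m\in\bar\cM_1$, let $J^\flat(m)$ be $J$ evaluated on the limit map, ignoring the atoms. By Fatou's lemma, $J^\flat$ is lower semicontinuous and bounded.

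\begin{lemma}\label{noatom} There are an open set $\cN\subset\bar\cM_1$ and a function
$$R=\sum_i\kappa_i\,{\rm d}^2(\cdot,m_i)-\sum_i\kappa_i'\log|\Lambda_i|\ \geq0$$
on $\cN$, with the following properties. The sums are finite, the coefficients are positive, and $\sum\kappa_i\leq\delta$. Each $\Lambda_i$ is a holomorphic function of the restriction of $f$ to a fixed circle inside the domain. The infimum of $J+R$ on $\cN\cap\cM_1$ is at most $\inf J+\delta$, and some minimising sequence converges to a point of $\cN$ without atoms.
\end{lemma}

{\bf Proof:} Start with $R=0$ and $\cN=\bar\cM_1$. Suppose that a minimising sequence $f_k$ converges to $m\in\cN$, with an atom at $x_0$. Choose a small closed disc $D$ about $x_0$, containing no other atom, which the limit map sends into a coordinate ball of $Y_0$, with coordinates $y_j$. By $\eps$-regularity,
$$\Lambda(f)=\int_{\partial D}\sum_jy_j(f(x))\,g_j(x)\,dx$$
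is defined and continuous on a closed ball $\cN'\subset\cN$ about $m$, for any $g_j$ in the disc algebra of $D$.

If $\Lambda(f_k)=0$ for all choices of the $g_j$, then the functions $y_j\circ f_k$ extend holomorphically from $\partial D$ to $D$. In that case $f_k$ maps $D$ into the coordinate ball. For $k$ large the atom forbids this. By Baire's theorem we can therefore choose the $g_j$ so that $\Lambda(f_k)\neq0$ for all large $k$, and $|\Lambda|\leq1$ on $\cN'$.

Put $R'=R+\kappa_1{\rm d}^2(\cdot,m)-\kappa_1'\log|\Lambda|$. Fix $\kappa_1$ and let $\kappa_1'\to0$. Testing on the $f_k$ shows that $\inf_{\cN'}(J+R')\to\inf_{\cN}(J+R)$. Hence the limits $m'$ of minimising sequences for $J+R'$ tend to $m$, and they are eventually interior to $\cN'$.

Now $\Lambda(m')\neq0$, so the map underlying $m'$ does not send $D$ into the coordinate ball. These maps must themselves concentrate a definite area in $D$ as $m'\to m$. The term $\delta\cA$ then gives
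$$J^\flat(m')\geq J^\flat(m)+c\delta/M$$
for small $\kappa_1'$, with $c>0$ fixed. Replace $(R,\cN,m)$ by $(R',{\rm int}\,\cN',m')$ and repeat. Since $J^\flat$ is bounded, the process stops. The coefficients, and the increase of the infimum, can be made as small as we wish at each step. $\square$

\begin{lemma}\label{regular} The limit $(\tau,r,f)$ in Lemma \ref{noatom} belongs to $\cM$. It is thus a local minimum of $J+R$, and $J\leq\inf J+\delta$ there.
\end{lemma}

{\bf Proof:} The map $f$ is not contained in $E$, because $\oint\Phi(f)<\infty$ and $t(f(0))\notin S$. By Hurwitz's theorem it misses $E$ in the interior. It remains to study the boundary. Constants in this proof may depend on $f$.

Rescale $z$ so that $r=1$, and put $d=1-|z|$. Let $a(s)$ be the area of $\hat f$ on $\{d<s\}$. Let $u$ be the Green potential, in the $z$-disc, of the area measure of $\hat f$ on the collar. By $\eps$-regularity $|\hat f'|=o(1/d)$, so $u\to0$ uniformly as $d\to0$.

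Write $P$ for the Poisson integral. Since $\cL\log\Phi\geq-C\omega$ on $U$, the maximum principle on the collar gives, near the boundary,
$$\log\Phi(f)\leq P[\log\Phi(f)]+Cu+Cd.$$
This holds first for the minimising sequence. It passes to the limit because the bound on $\oint\Phi$ makes $\log\Phi$ uniformly integrable. By Jensen's inequality,
$$\oint_{d=s}\Phi(f)\leq\oint\Phi(f)+Cs+C\oint_{d=s}u\,P[\Phi(f)].$$
The last mean equals $\int W_s|\hat f'|^2$, where $W_s$ is the Green potential of the density $P[\Phi(f)]$ on the circle $d=s$. Where $d\geq2s$ we have $W_s(z)\leq Cs\,P[\Phi(f)]((1-s)z)$. Elsewhere $W_s\leq Cs\max_{d=s}P[\Phi(f)]$. As $P[\Phi(f)]=o(1/d)$, we get
$$W_s\leq\sigma\min(1,s/d)+C_\sigma s\qquad\text{for every }\sigma>0.$$

The restriction of $f$ to $\Omega_{\tau,1-s}$ belongs to $\cM$, and we compare it with $f$. Under this restriction $\int G|f'|^2$ does not increase, and $\cA$ drops by $a(s)$. The mean of $\Theta(\gamma)$ increases by at most $Cs$: since $\Theta$ is convex, $\Theta(\gamma)$ lies below the harmonic extension of its boundary values. The terms $K(1-r)$ and $R$ change by $O(s)$. Since $J^\flat+R$ at $f$ is at most the infimum, we obtain, for every $\sigma>0$,
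$$a(s)\leq C_\sigma s+\sigma\int\min(1,s/d)|\hat f'|^2\leq C'_\sigma s+\sigma sI(s),\qquad I(s)=\int_s^{s_0}\frac{a(s')}{s'^2}\,ds'.$$
Thus $-sI'\leq C'_\sigma+\sigma I$, so $I=O(s^{-\sigma})$ and $a(s)=O(s^{1-\sigma})$.

By $\eps$-regularity, $|\hat f'|=O(d^{-(1+\sigma)/2})$. Summing over dyadic layers, $\hat f$ is of class $W^{1,3}$, and it is H\"older of exponent $1/3$. The hyperbolic metric is complete, so $|\gamma|<\eta$ on the boundary. If $f$ met $E$ at a boundary point $\theta_0$, we would have $\Phi(f)\geq c|\theta-\theta_0|^{-2}$, since $p_i\geq3$. This is not integrable. $\square$

\medskip
As $\delta\to0$, $\inf J$ decreases to the infimum over $\cM$ of the functional with $\delta=0$. The two functionals differ by at least $\delta\cA/\cE$. So the extremal discs just found satisfy
\begin{equation}\label{small}
\delta\cA\to0\qquad\text{as }\delta\to0,\text{ with $A$ and $K$ fixed.}
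\end{equation}

\section{\bf THE SECOND VARIATION.}

We prove Proposition \ref{reach}. Let $(\tau,r,f)$ be given by Lemma \ref{regular}, and suppose that $\tau$ is interior to $O$. Put $\Omega=\Omega_{\tau,r}$ and
$$\lambda=K\cE.$$
Constants $C,c$ are now independent of $A,K,\delta$. Constants $C_K$ are independent of $\delta$.

Take a family as in Lemma \ref{deform}, with $\tau$ replaced by $\tau+\dot\tau\eps$, where $\dot\tau\in\{0,1\}$, and with $\iota_\eps$ preserving $z$ near the boundary. Let $w=v+\chi f'$. Near the boundary, $w$ is the velocity at fixed $z$, and the velocity of $\gamma$ is $dt(w)$. The terms $\log|\Lambda_i|$ are harmonic in $\eps$. So $\partial_\eps\db_\eps(J+R)\geq0$ gives
\begin{equation}\label{second}
\frac{|\partial_\eps\cE|^2}{\cE}\leq\partial_\eps\db_\eps\cE+\frac{\lambda}{\eta^2}\oint e^{2\Theta}|dt(w)|^2+\cE\Big(\dot\tau|\psi_{\tau\bar\tau}|+\delta+\delta\int G|v|^2\Big).
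\end{equation}

The first derivatives of the terms $\kappa_i'\log|\Lambda_i|$ need not be small, and we must account for them. Each $\Lambda_i$ was normalised by $|\Lambda_i|\leq1$. In Lemmas \ref{noatom} and \ref{regular} we used only that $-\kappa_i'\log|\Lambda_i|$ is a continuous nonnegative function of $\Lambda_i$, infinite exactly when $\Lambda_i=0$, and tending to zero pointwise elsewhere as $\kappa_i'\to0$. The same is true of
$$B_i=\kappa_i\log\big(1-\kappa_i'\log|\Lambda_i|\big).$$
{\it From now on we use the extremal disc obtained with the barriers $B_i$.} They satisfy $\partial_\eps\db_\eps B_i=-|\partial_\eps B_i|^2/\kappa_i$. Since $\sum\kappa_i\leq1$, the Cauchy--Schwarz inequality shows that (\ref{second}) holds with the additional term
\begin{equation}\label{extra}
\cE\,\Big|\sum_i\partial_\eps B_i\Big|^2
\end{equation}
on its left side.

\medskip
{\bf The frame.} Choose $L\geq3$ with $M\log L\leq L$. Choose a smooth metric $h$ on $U$ such that $\Phi^{-q}h$ extends to a smooth metric on $Y$, and such that above $\cK$ we have $h_0\leq h\leq C\Phi^q\omega$, with $h\leq2h_0$ where $\Phi\leq L$. By Lemma \ref{frame}, there is a holomorphic frame $e=(e_0,\dots,e_n)$ of $f^*T_Y$ which is orthonormal on $\partial\Omega$ for
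$$h_\lambda=\exp(2\Theta(\gamma))\,(h+\lambda|dt|^2).$$
The row vector $\beta=\sqrt\lambda\,dt(e)$ is holomorphic. On $\partial\Omega$ it satisfies $|\beta|\leq\exp(-\Theta)$, so $|\beta|\leq1$ in $\Omega$.

By hypothesis (2), $\log dV(e)$ is superharmonic. By (3), its boundary values are at least
$$-\log\lambda-C-C\Theta-C\,{\bf 1}_{\Phi>L}\log\Phi .$$
We have $\oint\Theta\leq1$, and $\oint{\bf 1}_{\Phi>L}\log\Phi\leq M(\log L)/L\leq1$. Since $dV\leq C\det\omega$ above $\cK$, it follows that
\begin{equation}\label{det}
\lambda\,|e_0\wedge\dots\wedge e_n|_\omega^2\geq c\qquad\text{for }|x|\leq2\rho.
\end{equation}

\begin{lemma}\label{flux} Suppose that, near $\partial\Omega$, $w=\sum w_je_j$, where the $w_j$ are polynomials of degree at most $2$ in $1/x$ and $\beta$, with coefficients bounded by $C_K$. Then $\partial_\eps\db_\eps\cA\leq C_K(1+\cA)$.
\end{lemma}

{\bf Proof:} The metric $h_\lambda$ is smooth on the bundle $T_Y(-q\sum p_iE_i)\boxtimes T_{D(0,\eta)}$. Our maps stay in a compact part of $Y$, the hyperbolic disc is homogeneous, and $K\leq\lambda\leq KM$. So the curvature is bounded by $C_K$.

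Let $H$ be the Gram matrix of $e$ for $h_\lambda$. It equals $I$ on $\partial\Omega$ and its Laplacian is in $L^{3/2}$. Hence $H\in W^{2,3/2}\subset C^{2/3}$, and
$$\log(1+{\rm tr}H)-\frac{\log\det H}{n+2}-\log(n+2)=O({\rm dist}(\cdot,\partial\Omega)^{4/3}).$$
The Laplacian of this function is integrable, and a cutoff shows that its integral is zero. On the other hand $|\partial\db\log\det H|\leq C_K|\hat f'|^2$, and
$$\partial\db\log(1+{\rm tr}H)\geq\frac{|\nabla e|^2}{(1+{\rm tr}H)^2}-C_K|\hat f'|^2.$$
Therefore $\int|\nabla e|^2(1+{\rm tr}H)^{-2}\leq C_K\cA$.

By (\ref{closed}) and Stokes' formula, $\partial_\eps\db_\eps\cA=\int\partial\db\,\xi$ for any smooth function $\xi$ on $\Omega$ which equals $|w|_\omega^2+\cL\Theta(dt(w))$ near the boundary. Obtain $\xi$ from that expression by cutting it off where $x$ is near $0$ and where ${\rm tr}H\geq2n+2$. It is then a function of $(x,\hat f,e)$ with derivatives up to order two bounded by $C_K$. As $e$ is holomorphic,
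$$|\partial\db\,\xi|\leq C_K\big(1+|\hat f'|^2+|\nabla e|^2(1+{\rm tr}H)^{-2}\big).$$
Integrating gives the lemma. $\square$

\medskip
By (\ref{small}), the term $\delta\cA$ therefore contributes at most $1$ to $\partial_\eps\db_\eps\cE$ in the variations below, once $\delta$ is small.

\begin{lemma}\label{bounds} Write $f'=e\cdot a$, with $a:\Omega\to\C^{n+1}$ holomorphic. Then
$$\int|e|_\omega^2\,\nu\leq C,\qquad |\beta(0)|\geq c,\qquad \sup_{|x|\leq\rho}|a|\leq C\sqrt\lambda.$$
\end{lemma}

{\bf Proof:} Take $\dot\tau=0$ and $v=w=e_j$. By (\ref{closed}) and Green's formula,
$$\partial_\eps\db_\eps\int G|f'|^2=r^2\oint|e_j|^2-\int|e_j|^2\nu .$$
Since $\omega+\cL\Phi\leq h_\lambda$ on the boundary, (\ref{second}) gives
$$\int|e_j|^2\nu\leq C+\delta M\Big(1+\int G|e_j|^2\Big).$$
As $G\leq C\nu$, the first bound follows for small $\delta$.

On $|x|\leq2\rho$, the map $f$ lies above $\cK$, where $|dt|\geq c$. So (\ref{det}) gives $|\beta|\,|e|_\omega^n\geq c$ there. Also $|\beta(x)|\leq|\beta(0)|+C|x|$. By (\ref{nu}) and the first bound,
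$$\int_{|x|\leq\rho}|x|^{1/n-2}\big(|\beta(0)|+C|x|\big)^{-2/n}\leq C.$$
The integral tends to infinity as $\beta(0)\to0$. This proves the second bound.

For the metric $\omega+\lambda|dt|^2$, the frame $e$ has norm at most $1+|e|_\omega$, and its determinant is bounded below by (\ref{det}). Moreover $(t\circ f)'$ is bounded on $|x|\leq2\rho$. Cramer's rule gives there
$$|a|\leq C(1+|e|_\omega)^n(|f'|_\omega+\sqrt\lambda).$$
Now $\log|a|$ is subharmonic, and $\int_{|x|\leq2\rho}|f'|^2\leq C\cE\leq C\lambda$. The mean value inequality and the concavity of $\log$ give the third bound. $\square$

\medskip
{\bf Moving $\tau$.} Choose $k\in\C^{n+1}$ with $\beta(0)k=1$ and $|k|\leq C$. Set
$$\tilde a=(\beta k)\,a(0)-(\beta a(0))\,k+(\beta(0)a(0))\,k.$$
This is holomorphic, $\tilde a(0)=a(0)$, and $|\tilde a|\leq C\sqrt\lambda$ on $\Omega$. Because $b_\tau'(0)=0$, we have $\beta(0)a(0)=\sqrt\lambda\,\gamma'(0)$. Hence
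$$dt(e\cdot\tilde a)=(\beta k)\,\gamma'(0).$$
This is the purpose of the branch point: $e\cdot\tilde a$ is vertical up to an error proportional to $\gamma$.

Using a cutoff, let $\iota_\eps$ be the identity near $0$ and $x\sqrt{1-\eps/x^2}$ for $|x|\geq\rho$. It maps $\Omega_{\tau,r}$ onto $\Omega_{\tau+\eps,r}$ and preserves $z$. Apply Lemma \ref{deform} with $\dot\tau=1$ and
$$v=\frac{e\cdot(a-\tilde a)}{2x},\qquad\text{so that}\qquad w=-\frac{e\cdot\tilde a}{2x}\quad\text{for }|x|\geq\rho.$$
On the boundary,
\begin{equation}\label{bd}
|w|^2_{h_\lambda}\leq C\lambda,\qquad |dt(w)|\leq C|\gamma'(0)|\exp(-\Theta).
\end{equation}
By Lemma \ref{bounds}, $|v|\leq C\sqrt\lambda\,|e|+C|f'|$ throughout $\Omega$. So $\int G|v|^2\leq C\lambda$ and $\int_{|x|\geq\rho}|w|^2\leq C\lambda$.

Split $G$ into a function of $z$ supported near the boundary and a function of $(x,\tau)$ with compact support. The latter is superharmonic and independent of $\tau$ near $x=0$. Apply (\ref{closed}) in the coordinate $z$ to the first part and in the coordinate $x$ to the second, and integrate by parts. All derivatives of the cutoff, and all $\tau$-derivatives, are supported where $G\geq c$. We get
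$$\partial_\eps\db_\eps\int G|f'|^2\leq\oint|w|^2+C\int G(|v|^2+|f'|^2)+C\int_{|x|\geq\rho}|w|^2.$$
With (\ref{bd}) and Lemma \ref{flux}, this gives $\partial_\eps\db_\eps\cE\leq C\lambda$. Divide (\ref{second}), with its additional term (\ref{extra}), by $\cE$. For small $\delta$,
\begin{equation}\label{grad}
|\partial_\eps\log\cE|^2+\Big|\sum_i\partial_\eps B_i\Big|^2\leq CK+|\psi_{\tau\bar\tau}|.
\end{equation}
Next, $|\partial\Theta/\partial\gamma|\leq C|\gamma|\exp\Theta$ and $|\gamma|^2\leq C\Theta$. By (\ref{bd}) and Cauchy's estimate,
$$\Big|\partial_\eps\oint\Theta\Big|\leq C|\gamma'(0)|\oint|\gamma|\leq C\oint\Theta .$$
The first derivative of $J+R$ vanishes. Together with (\ref{grad}) and (\ref{budget}), this yields
$$|\psi_\tau|\leq C\Big(\sqrt K+|\psi_{\tau\bar\tau}|^{1/2}+K\oint\Theta\Big)\leq3C\psi$$
once $K$ is large in terms of $A$. But $|\psi_\tau|\geq A\psi/2$. For $A>6C$ this is a contradiction.So $\tau\in\partial O$. Proposition \ref{reach} and Theorem \ref{glue} are proved. $\square$

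\section{\bf SINGULAR CALABI-YAU AND FANO FIBRES.}

Let $p:X'\to T'$ be a fibration of normal compact complex spaces, of relative dimension $n\geq1$, with $X'$ K\"ahler. Let $(X',\Delta')$ be klt, with coefficients $1-1/m_i$. Assume that $-(K_{X'}+\Delta')$ is $p$-ample, or is the pull-back of a $\Q$-line bundle on $T'$. Let $Z\subset X'$ be an analytic set of codimension at least $2$, outside which $(X',\Delta')$ is an orbifold.

Fix a K\"ahler log resolution $\hat X\to X'$ which is an isomorphism off $Z$ and makes the ideal of $Z$ invertible. Take a filtration of $Z$ by analytic sets $Z_j$ with smooth differences. There is a smooth dense Zariski open set $T^\circ\subset T'$ above which $\hat X$ is log smooth and the strata $Z_j\setminus Z_{j-1}$ are smooth of relative dimension at most $n-2$. Let $\omega'$ be a K\"ahler form on $X'$.

The next lemma is a relative form of the Andreotti--Grauert concavity of $X'\setminus Z$; compare [D90].

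\begin{lemma}\label{concave} Above any compact subset of $T^\circ$ there is a function $\ell$ with the following properties.

{\bf (1)} On $\hat X$, $\ell+\log|g|^2$ is smooth if $g$ is a local generator of the ideal of $Z$.

{\bf (2)} At each point of $X'\setminus Z$ close to $Z$, we have $\cL\ell\leq-\omega'$ on some $2$-plane tangent to the fibre of $p$.
\end{lemma}

{\bf Proof:} Take the closure of the set of tangent spaces to the fibres of $X'\setminus Z$, in the Grassmannians of local embeddings. It is proper over $X'$. The Levi form of a smooth function gives a continuous family of Hermitian forms on these $n$-planes. Call the function good at a plane if this form has two positive eigenvalues. This is an open condition.

Let $\vartheta_j$ be the sum of the squared moduli of local generators of the ideal of $Z_j$, glued by a partition of unity. At planes above $Z_j$ its Levi form is semipositive. Above $Z_j\setminus Z_{j-1}$ its kernel is tangent to the fibre of this stratum, so its rank is at least $2$. By compactness, if $\vartheta$ is good above $Z_{j-1}$, then $\vartheta+C\vartheta_j$ is good above $Z_j$ for large $C$. By induction we obtain a function $\vartheta$ which is good above $Z$, hence uniformly near $Z$.

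Let $u$ be a function with $\cL u\geq-C\omega'$ and logarithmic poles along the ideal of $Z$, obtained by gluing the local functions $\log\sum|g_i|^2$ with a regularised maximum [D90]. Take $\ell=-u-C'\vartheta$ with $C'$ large. $\square$

\begin{theorem}\label{lift} Let $g:B\to T'$ be holomorphic on a disc. Let $S\subset B$ be finite, with $g(B\setminus S)\subset T^\circ$. For each $s\in S$, let $\sigma_s$ be a germ at $s$ of a lift of $g$ to $X'$, not contained in $Z\cup{\rm Supp}\,\Delta'$. Let $N\geq0$.

Then near any closed rectangle in $B$ there is a lift of $g$ which has the $N$-jets of the $\sigma_s$ and which, off $S$, is a map to the orbifold $(X'\setminus Z,\Delta')$.
\end{theorem}

{\bf Proof:} We may shrink $B$ slightly. Resolve the main component of $B\times_{T'}\hat X$ by blowing up above $S$. Each $\sigma_s$ lifts to a local section. Blow up the point where it meets the fibre, and repeat this many times. Let $F_s$ be the last exceptional divisor, with the other components of the fibre removed. The projection $t$ to $B$ is submersive along $F_s$. Every section through $F_s$ has the $N$-jet of $\sigma_s$. Also $F_s$ misses the strict transforms of the horizontal divisors coming from $Z$ and $\Delta'$.

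Resolve further, above $S$ and away from the $F_s$, to get normal crossings. This gives a K\"ahler manifold $(Y_0,\omega_0)$. Let $E$ consist of the horizontal divisors above $Z$ and the components of $t^{-1}(S)$ other than the $\bar F_s$. Define $Y$ by putting the multiplicities $m_i$ on the horizontal part of $\Delta'$, and a large multiplicity on the horizontal part of $E$. Let $\omega=\omega_0+\cL\varphi_0$ be the K\"ahler form of \S 3. A section of $U=Y\setminus E$ solves our problem, so we check the hypotheses of Theorem \ref{glue}. Hypothesis (1) is clear.

For (2), choose a smooth metric on $-(K_{X'}+\Delta')$ whose curvature is bounded below by a form pulled back from $T'$. Lift $g$ to a resolution of $T'$, and trivialise the pull-back to $B$ of its canonical bundle. These data and the form $dt$ define a smooth positive volume form on the orbifold $U$ above $B\setminus S$. After multiplication by $e^{-C|t|^2}$ it has ${\rm Ric}\geq0$.

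Locally on $Y_0$, this volume form is a smooth positive multiple of $|\alpha|^{2/m}$, with $\alpha$ a meromorphic $m$-canonical form. Multiplying by suitable powers of the $|t-s|$ makes it smooth and positive along each $F_s$, without changing its Ricci form. Call the result $dV$. Its exponents along the horizontal components of $E$ are discrepancies, and so exceed $-1$. Hence $dV/\det\omega$ is bounded there if the multiplicities are large enough.

For (3), work above $\cK$. Take $\ell$ from Lemma \ref{concave}, and put $\Phi=e^{m\ell}+C-\varphi_0$, with $m$ a large integer and $C$ large. This function has the required form. We extend it to $U$ by extending its smooth factor. The form
$$\Xi:=\omega+\cL\Phi=\omega_0+me^{m\ell}\big(\cL\ell+m|\partial\ell|^2\big)$$
satisfies $\pm\Xi\leq C\Phi^2\omega_0$. On vertical vectors $\omega_0\leq Ce^{m_0\ell}\omega'$ for some $m_0$, because $\hat X\to X'$ is an isomorphism off $Z$. The $2$-plane of the lemma contains a vector $\xi\neq0$ with $\partial\ell(\xi)=0$. For $m>m_0$ we get $(\Xi+\omega_0)(\xi)<0$ near $E$.

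Let $\Xi^+$ be the positive part of the restriction of $\Xi+\omega_0$ to the vertical space, extended by $\omega_0$-orthogonal projection. Near $E$ it has rank at most $n-1$. Set
$$h_0=\Xi^++C\Phi^4|dt|^2+\Phi^{-q'}\omega .$$
By the Cauchy--Schwarz inequality, $\Xi\leq h_0\leq C'\Phi^4\omega$. Near $E$, the rank bound gives
$$\det(h_0+\lambda|dt|^2)\leq C\lambda\,\Phi^{4n-q'}\det\omega .$$
Since $\det\omega\leq C\Phi^qdV$ for some $q\geq4$, it suffices to take $q'=4n+q$. Away from $E$ the inequalities hold by compactness. $\square$

\begin{corollary}\label{cy} Let $X$ be a connected compact K\"ahler space with klt singularities and torsion canonical class. Any finite set of jets of curves in $X_{\rm reg}$, at distinct points of a disc, is interpolated by a holomorphic map from that disc to $X_{\rm reg}$. In particular $d_{X_{\rm reg}}\equiv0$.
\end{corollary}

{\bf Proof:} Apply Theorem \ref{lift} with $T'$ a point, $Z={\rm Sing}\,X$, and a square containing the disc. For the last assertion, prescribe the values at $0$ and $1$ on discs whose radius tends to infinity. $\square$

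\medskip
By the decomposition theorem [C04a, 6.4], the corollary applies to every compact K\"ahler $V$-manifold with $c_1=0$.

\section{\bf SPECIAL MANIFOLDS.}

Let $(X,\Delta)$ be a compact connected K\"ahler orbifold in the sense of \S 3. For a rank one subsheaf $L\subset\Omega_X^j$, consider the meromorphic sections of $L^{\otimes k}$ which are holomorphic tensors in the orbifold charts. Let $\kappa_\Delta(L)$ be the growth exponent of the dimension of these spaces. The orbifold is {\bf special} if $\kappa_\Delta(L)<j$ for all $j>0$ and all $L$ ([C04b], [C11]). The manifold $X$ is special if $(X,0)$ is.

\begin{conjecture}[{[C04a, 7.1(2)]}]\label{conj} If $X$ is a special compact K\"ahler manifold, then $d_X\equiv0$.
\end{conjecture}

We use the minimal model program only through the following statement, the existence of a Mori fibre space or a good minimal model. For projective $X$, see [BCHM10] and [O26d]. For the K\"ahler case, see [HX26], [O26e] and [HL26]. Apart from the first, these are preprints of 2026. Theorem \ref{main} in dimension $n$ needs the statement only in dimensions at most $n$.

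\begin{theorem}\label{mmp} Let $(X,\Delta)$ be a compact K\"ahler orbifold. There is a bimeromorphic map $X\dashrightarrow X'$, whose inverse contracts no divisor, such that $X'$ is a normal compact K\"ahler space and $(X',\Delta')$ is klt, where $\Delta'$ is the image of $\Delta$. Moreover, there is a fibration $p:X'\to T'$ of one of two kinds:

{\bf (1)} $-(K_{X'}+\Delta')$ is $p$-ample and $\dim T'<\dim X$;

{\bf (2)} $K_{X'}+\Delta'$ is the pull-back of an ample $\Q$-line bundle on $T'$, and $\dim T'=\kappa(K_X+\Delta)$.
\end{theorem}

\begin{theorem}\label{main} Let $(X,\Delta)$ be a special compact K\"ahler orbifold. Let $s_1,\dots,s_l$ be distinct points of a disc $D\subset\C$, let $\sigma_i:(\C,s_i)\to X$ be holomorphic germs, and let $N\geq0$.

Then there is a holomorphic map $D\to X$ which has the $N$-jet of $\sigma_i$ at $s_i$ for every $i$, and which is a map to $(X,\Delta)$ away from the $s_i$.
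\end{theorem}

{\bf Proof:} We argue by induction on $\dim X$, the case of a point being trivial. We may assume $l\geq1$. We begin with two remarks.

First, by altering the germs beyond order $N$, we may suppose that they do not lie in a given proper analytic subset. They then define germs on any given bimeromorphic model, and sufficiently long jets on that model determine the $N$-jets on $X$.

Second, if the theorem holds for an orbifold, the solution can be made to miss a given analytic set of codimension at least $2$ away from the $s_i$. Indeed, solve the problem on a larger disc, and blow up the product above the $s_i$ as in the proof of Theorem \ref{lift}. The graph becomes a section of an orbifold submersion. After lifting to the manifold $P$ of \S 3, it has a tubular neighbourhood in a trivial bundle. A general constant section close to zero misses the given set over $D$.

{\bf The base.} Apply Theorem \ref{mmp}. Since $(X,\Delta)$ is special, $K_X+\Delta$ is not big, so $\dim T'<\dim X$. Choose $Z\subset X'$ of codimension at least $2$ such that $X'\setminus Z$ is identified with an open subset of $X$. Take $T^\circ$ as in \S 7.

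By flattening and resolution, $p$ has a neat model $\tilde p:\tilde X\to T$ in the sense of [C04b]. Here $\tilde X$ and $T$ are compact K\"ahler manifolds, $\tilde X$ dominates $X$ and $X'$, and $T$ dominates $T'$. Every divisor of $\tilde X$ whose image in $T$ has codimension at least $2$ is exceptional over $X$. We can also arrange that, outside a simple normal crossing divisor $\Sigma$, the manifold $T$ is identified with an open subset of $T^\circ$.

Give a prime divisor $F$ of $\tilde X$ the multiplicity $m(F)$ which it has in $(X,\Delta)$, or $\prod m_i$ if it is exceptional over $X$. For a component $H$ of $\Sigma$, put
$$m(H)=\min_{\tilde p(F)=H}m(F)\,{\rm ord}_F(\tilde p^*H),\qquad \Delta_T=\sum_H\big(1-1/m(H)\big)H.$$

The orbifold $(T,\Delta_T)$ is special, as in [C11]; we recall the reason. Let $y$ be a local equation of $H$. A tensor is holomorphic in the orbifold chart at a general point of $H$ exactly when each term containing $k$ factors $dy$ has a coefficient of order at least $-k(1-1/m(H))$. Substituting for $y$ a function which vanishes to order $m'\geq m(H)$ gives such a term order at least $k(m'/m(H)-1)\geq0$.

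By neatness, every prime divisor of $X$ dominates either $T$ or a divisor of $T$. So orbifold tensors on $(T,\Delta_T)$ pull back to orbifold tensors on $(X,\Delta)$ in codimension one, hence everywhere. A sheaf $L\subset\Omega^j_T$ with $\kappa_{\Delta_T}(L)\geq j>0$ would thus contradict the specialness of $(X,\Delta)$.

{\bf The disc in the base.} Take the $\sigma_i$ general beyond order $N$, and lift them to germs $\tilde\sigma_i$ in $\tilde X$. Let $B$ be a disc containing a closed square which contains $D$. By induction there is $g:B\to T$ with the $N'$-jets of the $\tilde p\circ\tilde\sigma_i$, for $N'$ large, which is a map to $(T,\Delta_T)$ elsewhere. After shrinking $B$ slightly, $S=\{s_i\}\cup g^{-1}(\Sigma)$ is finite. By the second remark, we may assume that away from the $s_i$ the disc meets $\Sigma$ only at general points of its components.

{\bf Local lifts.} The map $\tilde p$ is generically submersive along $\tilde\sigma_i$. So, for $N'$ large, the implicit function theorem in Tougeron's form gives a germ of lift of $g$ at $s_i$ with the $N$-jet of $\tilde\sigma_i$.

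At any other $s\in S$, the disc meets one component $H$, to an order divisible by $m(H)$. Let $F$ attain the minimum defining $m(H)$, and put $k={\rm ord}_F(\tilde p^*H)$. At a general point of $F$ above $g(s)$ there are coordinates with $F=\{x=0\}$ and $\tilde p(x,x',x'')=(x^k,x')$. Extracting a $k$-th root lifts $g$ to a germ which meets $F$ to an order divisible by $m(F)$. It meets no other exceptional divisor, and no other component of the strict transform of $\Delta$. Its image in $X$ is therefore a germ of map to $(X,\Delta)$. So is any germ sharing a long enough jet with it.

Apply Theorem \ref{lift} to the images in $X'$ of all these germs, with long jets. The resulting disc defines a holomorphic map $D\to X$. Off $S$ it takes values in $(X'\setminus Z,\Delta')$, which is open in $(X,\Delta)$. At the points of $S$ it has the required jets or orders of contact. $\square$

\begin{corollary} Conjecture \ref{conj} holds. The Kobayashi--Royden infinitesimal pseudometric of a special compact K\"ahler manifold also vanishes on every tangent vector.
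\end{corollary}

{\bf Proof:} Take $\Delta=0$. On discs of arbitrarily large radius, prescribe either the values at $0$ and $1$, or the $1$-jet at $0$. $\square$

\medskip
By [C04b], this applies to all compact K\"ahler manifolds of Kodaira dimension zero, to all those of algebraic dimension zero, and to the very general fibres of the core of any compact K\"ahler manifold.

Our discs are controlled only at finitely many points, so they need not converge as their radius grows. Campana's conjecture on dense entire curves would follow from a positive answer to the next question.

\begin{question} In Theorem \ref{main}, can one also approximate a given map uniformly on a smaller disc?
\end{question}

\section{\bf BIBLIOGRAPHY}

[BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan. Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. 23 (2010), 405--468.

[BP87] J. Borwein, D. Preiss. A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions. Trans. Amer. Math. Soc. 303 (1987), 517--527.

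[BL00] G. Buzzard, S. Lu. Algebraic surfaces holomorphically dominable by $\C^2$. Invent. Math. 139 (2000), 617--659.

[C04a] F. Campana. Orbifoldes \`a premi\`ere classe de Chern nulle. arXiv preprint, February 2004.

[C04b] F. Campana. Orbifolds, special varieties and classification theory. Ann. Inst. Fourier 54 (2004), 499--630.

[C11] F. Campana. Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes. J. Inst. Math. Jussieu 10 (2011), 809--934.

[CW23] F. Campana, J. Winkelmann. Dense entire curves in rationally connected manifolds. Algebr. Geom. 10 (2023).

[D90] J.-P. Demailly. Cohomology of $q$-convex spaces in top degrees. Math. Z. 204 (1990), 283--295.

[DGX26] Y.-H. Du, B. Guo, S.-Y. Xie. Analytic construction of rational curves on Fano manifolds. arXiv:2609.11612.

[F17] F. Forstneri\v c. Stein Manifolds and Holomorphic Mappings. Second edition, Springer (2017).

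[HX26] C. Hacon, L. Xie. On the K\"ahler MMP and the transcendental base-point-free theorem. arXiv:2607.24986.

[HL26] Z. Hu, K. Liu. Good minimal models and termination with scaling for compact K\"ahler pairs. arXiv:2611.41013.

[I26] M. Iwai. An exposition of Kobayashi's canonical ampleness conjecture. arXiv:2611.35597.

[KL22] L. Kamenova, C. Lehn. Non-hyperbolicity of holomorphic symplectic varieties. arXiv preprint (2022).

[KLV14] L. Kamenova, S. Lu, M. Verbitsky. Kobayashi pseudometric on hyperk\"ahler manifolds. J. London Math. Soc. 90 (2014), 436--450.

[LSWZ26] Y. Li, H. Sun, Z. Wang, X. Zhou. Disc functionals and rational curves. arXiv:2611.30833.

[O26a] OpenAI. The abelianity conjecture for special compact K\"ahler manifolds. Preprint, September 2026.

[O26b] OpenAI. Canonical ampleness of compact hyperbolic K\"ahler manifolds. Preprint, September 2026.

[O26c] OpenAI. Every complex $K3$ surface is Oka. Preprint, September 2026.

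[O26d] OpenAI. Log abundance in characteristic zero. Preprint, September 2026.

[O26e] OpenAI. Log abundance for compact K\"ahler spaces under logarithmic Iitaka subadditivity. Preprint, October 2026.

[WM57] N. Wiener, P. Masani. The prediction theory of multivariate stochastic processes, I. Acta Math. 98 (1957), 111--150.

[XZ26] S.-Y. Xie, S. Zhao. Periods of Oka $K3$ surfaces are dense. arXiv:2608.24392.

\end{document}
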